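\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[The smallest components of the Hilbert scheme]{The smallest components of the Hilbert scheme of $n$ points have dimension (almost) $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge 4$, the least dimension of an irreducible component of the Hilbert scheme of $n$ points in $\A^d$ is $n+o(n)$. The same method shows that the length inequality behind Huneke's theorem on products of ideals is asymptotically sharp, and it gives Gorenstein ideals $I$ with $\lambda(I/I^2)<42\,\lambda(S/I)$ in any number of variables.
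\end{abstract}


\maketitle

This note determines how much room there is in a basic inequality between lengths. Let $(S,\m)$ be an unramified regular local ring of dimension $d\ge2$, and write $\lambda$ for length. For nonzero modules $M,N$ of finite length, put
$$\rho_S(M,N)=\frac{\lambda(\Tor_1^S(M,N))}{\lambda(M\otimes_SN)}.$$
Lichtenbaum's theorem on partial Euler characteristics \cite{L} implies that $\rho_S(M,N)>1$. For $M=N=S/\m$ the ratio is $d$. Can it be close to $1$ when $M=S/I$ and $N$ is another quotient of $S$, or the canonical module of $S/I$?

The first case comes from Huneke's paper \cite{Hu}. If $J$ and $K$ are $\m$-primary, then $\Tor_1^S(S/J,S/K)=(J\cap K)/JK$ is a submodule of $S/JK$ killed by $J+K$. So the type of $S/JK$ is at least $\rho_S(S/J,S/K)$, and this is in essence Huneke's proof that $S/JK$ is not Gorenstein. He asked whether the type is at least $d$, and whether his theorem holds for ramified rings. A bound $\rho_S(S/J,S/K)\ge d$ would answer both questions. We do not decide them here, but Theorem 4 shows that even the bound $\rho_S(S/J,S/K)\ge2$ is false.

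The second case is a problem about the Hilbert scheme $\Hilb^n(\A^d)$. From now on $k$ is an algebraically closed field of any characteristic, $S=k[x_1,\dots,x_d]$ and $\m=(x_1,\dots,x_d)$. Let $I$ have colength $n$ and let $\omega$ be the canonical module of $S/I$. The tangent space $\Hom_S(I,S/I)$ at $[I]$ is dual to $\Tor_1^S(S/I,\omega)$, so its dimension is $n\,\rho_S(S/I,\omega)$.

The component of $\Hilb^n(\A^d)$ containing the reduced schemes has dimension $dn$, and for $d\ge2$ the largest components have dimension of order $n^{2-2/d}$ \cite{BI}. Much less is known about the smallest ones. Iarrobino and Emsalem \cite{IE} found the first components of dimension less than $dn$, and Jelisiejew \cite{J1} found an infinite family. The closest earlier work is that of Satriano and Staal \cite{SS}, who answered Iarrobino's question \cite{I} whether the punctual Hilbert scheme can have a component of dimension less than $(d-1)(n-1)$. They showed that in characteristic zero the ideals
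$$(x_1,x_2)^a+(x_3,x_4)^b+(x_1x_3-x_2x_4),\qquad a,b\ge2,$$
are smooth points of $\Hilb^n(\A^4)$, on components whose dimension is asymptotic to $4n/3$ when $a=b$. We know of no earlier components whose dimension per point stays bounded as $d$ grows.

We start with a lower bound. It uses the familiar device of varying one matrix in the commutant of the others, and it may well be known.

\begin{prop}
Every irreducible component of $\Hilb^n(\A^d)$ has dimension at least $n+d-1$.
\end{prop}

\begin{proof}
Let $Z$ be a component, and let $[I]\in Z$ lie on no other component. Put $A=S/I$, let $X_i$ be multiplication by $x_i$ on $A$, and let $E$ be the algebra of $k$-linear endomorphisms of $A$ commuting with $X_2,\dots,X_d$. Consider the set $U$ of triples $(Y,a,t)\in E\times A\times k^{d-1}$ such that $a$ generates $A$ when $S$ acts through $Y,X_2+t_2,\dots,X_d+t_d$. It is open and contains $(X_1,1,0)$. Taking the annihilator of $a$ defines a morphism $U\to\Hilb^n(\A^d)$. The image is irreducible and contains $[I]$, so it lies in $Z$.

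If $(Y',a',t')$ has the same image as $(Y,a,t)$, there is $\gamma\in GL(A)$ with
$$Y'=\gamma Y\gamma^{-1},\qquad a'=\gamma a,\qquad X_i+t_i'=\gamma(X_i+t_i)\gamma^{-1}\quad(i\ge2).$$
Then $t_i'-t_i$ is a difference of eigenvalues of $X_i$, so only finitely many $t'$ occur. For each of them, $\gamma$ lies in a single coset of $E^\times$. The fibers therefore have dimension at most $\dim E$, and $\dim Z\ge n+d-1$.
\end{proof}

From dimension four on, this bound is asymptotically exact.

\begin{thm}
Let $d\ge4$. For every $\epsilon>0$ there is an $\m$-primary ideal $I\subset S$ such that
$$\lambda(\Hom_S(I,S/I))<(1+\epsilon)\,\lambda(S/I).$$
The least dimension of an irreducible component of $\Hilb^n(\A^d)$ is $n+o(n)$ as $n\to\infty$.
\end{thm}

Monomial ideals of $S$ are smoothable, so they cannot serve. We use monomial ideals in a singular toric ring $T$ of dimension $d-1$ instead, and move them to $S$ through a hypersurface birational to $T$. As in Hilbert--Kunz theory \cite{M}, a finite birational change of rings does not affect the leading terms of lengths. The equation of the hypersurface then adds at most $1$ to our ratios, however singular $T$ may be.

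Let $T$ be a finitely generated graded domain of dimension $d-1\ge1$ with $T_0=k$. Choose a separable Noether normalization \cite[Theorem 4.2.2]{HS} and an element of $T$ which is primitive for the resulting field extension. After subtracting constant terms from these $d$ elements, we have a map $S\to T$ sending $\m$ into $T_+$, such that $T$ is finite and birational over the image $R$. Thus $R=S/(f)$ for some $f$, and $cT\subseteq R$ for some nonzero $c\in R$.

Let $q$ run through an infinite set of positive integers. Call a sequence of ideals $J_q\subset T$ \emph{admissible} if, for some constant $N$ and all large $q$,
$$\m^{Nq}T\subseteq J_q\qquad\text{and}\qquad\lambda(T/J_q)\ge q^{d-1}/N.$$
The first condition holds if $J_q$ contains all forms of degree at least $Nq$. A \emph{shadow} of $J_q$ is a sequence of ideals $\fa_q\subseteq R$ such that
$$\m^{Nq}R\subseteq\fa_q,\qquad cJ_q\subseteq\fa_q,\qquad c\,\fa_q\subseteq J_q$$
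for some $N$ and some nonzero $c\in R$, both independent of $q$. We may always assume that $cT\subseteq R$. Every admissible sequence has the shadow
\begin{equation}\label{shadow}
\fa_q=cJ_q+(x_1^{Nq},\dots,x_d^{Nq})R\subseteq J_q.
\end{equation}

\begin{lemma}
Let $J_q\subseteq K_q$ be admissible sequences with shadows $\fa_q$ and $\fb_q$. Let $I_q$ and $I_q'$ be the preimages in $S$ of $\fa_q$ and $\fb_q$.
\begin{enumerate}
\item[(a)] $\lambda(S/I_q)=\lambda(R/\fa_q)=\lambda(T/J_q)+O(q^{d-2})$. In particular, $I_q$ is $\m$-primary for large $q$.
\item[(b)] $\rho_R(R/\fa_q,R/\fb_q)=\rho_T(T/J_q,T/K_q)+o(1)$, and
$$\rho_S(S/I_q,S/I_q')\le1+\rho_R(R/\fa_q,R/\fb_q).$$
\item[(c)] If the number of generators of $J_q$ is bounded and $\fa_q$ is given by \eqref{shadow}, then
$$\lambda(\Hom_S(I_q,S/I_q))\le\lambda(S/I_q)+\lambda(\Hom_T(J_q,T/J_q))+O(q^{d-2}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
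We omit the index $q$. For a fixed finitely generated $R$-module $M$ and a fixed $e$, the module $M/c^eM$ has dimension at most $d-2$. Hence
\begin{equation}\label{small}
\lambda\big(M/(c^eM+\m^{Nq}M)\big)=O(q^{d-2}).
\end{equation}

(a) Multiplication by $c$ gives maps $R/\fa\to T/J$ and $T/J\to R/\fa$. Both composites are multiplication by $c^2$. By \eqref{small}, applied to $M=R$ and $M=T$, both maps have cokernels of length $O(q^{d-2})$.

(b) The sequences $JK$ and $J+K=K$ are admissible, with shadows $\fa\fb$ and $\fa+\fb$. The first statement follows from (a), the identity
$$\lambda\big((\fa\cap\fb)/\fa\fb\big)=\lambda(R/\fa\fb)-\lambda(R/\fa)-\lambda(R/\fb)+\lambda(R/(\fa+\fb)),$$
and the same identity in $T$. For the second, the kernel of $(I\cap I')/II'\to(\fa\cap\fb)/\fa\fb$ is generated by the class of $f$ and is killed by $I+I'$.

(c) Evaluation at $f$ is a map $\Hom_S(I,S/I)\to S/I$ with kernel $\Hom_R(\fa,R/\fa)$, so it suffices to compare this kernel with $\Hom_T(J,T/J)$. Let $\pi:R/\fa\to T/J$ be the natural map. For $\theta\in\Hom_R(\fa,R/\fa)$ define $\theta':J\to T/J$ by $\theta'(y)=\pi(c\,\theta(cy))$. If $t\in T$, then $ct\in R$, and so
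$$c\,\theta(cty)=\theta(c^2ty)=(ct)\,\theta(cy).$$
Thus $\theta'$ is $T$-linear. Suppose that $\theta'=0$. Applying $c:T/J\to R/\fa$ gives $c^2\theta(cy)=0$ for all $y\in J$, and therefore $c^3\theta(y)=0$ for all $y\in\fa$. Since $T$ is finite over $R$, the number of generators of $\fa$ is bounded. So the kernel of $\theta\mapsto\theta'$ embeds in a bounded number of copies of $(0:_{R/\fa}c^3)$. This last module has the same length as $R/(\fa,c^3)$, which is $O(q^{d-2})$ by \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Put $s=d-2\ge2$, and let $T$ be the homogeneous coordinate ring of the Segre embedding of $(\mathbb P^1)^s$. It has dimension $d-1$; for $s=2$ it is the quadric cone used in \cite{SS}. A basis of $T$ is given by the monomials $[h;u]$, where $h\ge0$ is the degree, $u\in\Z^s$, and $0\le u_i\le h$ for all $i$. They multiply by adding indices.

Fix an integer $B\ge2$ and put $b_i=B^{3^{i-1}}$, so that
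\begin{equation}\label{growth}
(b_1\cdots b_{l-1})^2/b_l=1/B\qquad(1\le l\le s).
\end{equation}
Let $q$ be a multiple of $b_s$ and put $r_i=q/b_i$, so that $r_1>\dots>r_s$. Let $\Gamma$ be the grid of points $g$ with $g_i\in\{0,r_i,2r_i,\dots,q\}$ for each $i$. Let $J=J_q$ be generated by the monomials $[q;g]$ with $g\in\Gamma$. The number of generators does not depend on $q$.

For $e\in\Z$, let $G_i(e)$ be the set of integers in $[0,q)$ whose least nonnegative residue modulo $r_i$ exceeds $e$. A monomial $[q+e;u]$ is divisible by $[q;g]$ exactly when $g_i\le u_i\le g_i+e$ for all $i$. Hence
\begin{equation}\label{gaps}
[q+e;u]\notin J\quad\Longleftrightarrow\quad u_i\in G_i(e)\text{ for some }i.
\end{equation}
In particular, $J$ contains all forms of degree at least $2q$. Also
\begin{equation}\label{colength}
\lambda(T/J)\ge\sum_{h=0}^{q-1}(h+1)^s\ge\frac{q^{s+1}}{s+1},
\end{equation}
so the sequence is admissible.

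We bound $\Hom_T(J,T/J)$ by sliding along the generators, in the spirit of Haiman's arrows \cite{Ha}. This module is $\Z^{s+1}$-graded. An element $\theta$ of degree $(e;\xi)$ has the form
$$\theta([q;g])=a_g\,[q+e;g+\xi],\qquad a_g\in k,$$
where we set $a_g=0$ unless $[q+e;g+\xi]$ is a monomial of $T$ outside $J$.

\medskip

\emph{Claim. Suppose that $a_g\ne0$ and $g_i+\xi_i\in G_i(e)$, and let $j\ne i$ satisfy $r_j<r_i-1-e$. Then $a_{g'}=a_g$ for every $g'\in\Gamma$ which differs from $g$ only in the $j$th coordinate. Moreover $0\le\xi_j\le e$.}

\medskip

By induction it is enough to prove the first statement when $g_j'=g_j\pm r_j$. Let $\nu>e$ be the residue of $g_i+\xi_i$ modulo $r_i$, and put $p=\min(r_j,r_i-1-\nu)$. Then $g_i+\xi_i+p$ lies in $[0,q)$ and has residue $\min(\nu+r_j,r_i-1)>e+r_j$. So it belongs to $G_i(e+r_j)$.

Let $y$ agree with $g$, except that $y_i=g_i+p$ and $y_j=\max(g_j,g_j')$. All entries of $y-g$ and $y-g'$ lie in $[0,r_j]$, so we have the relation
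$$[r_j;y-g]\,[q;g]=[r_j;y-g']\,[q;g']$$
in $T$. Applying $\theta$ gives $(a_g-a_{g'})[q+e+r_j;y+\xi]=0$ in $T/J$. This monomial lies in $T$ because it is a multiple of $[q+e;g+\xi]$, and it lies outside $J$ by \eqref{gaps}. Hence $a_{g'}=a_g$. In particular, $[q+e;g'+\xi]$ is a monomial of $T$ for all $g'$ as in the claim. Taking $g_j'=0$ gives $\xi_j\ge0$, and taking $g_j'=q$ gives $\xi_j\le e$. This proves the claim.

Suppose that $e<0$ and $a_g\ne0$. Then $g_1+\xi_1\in G_1(e)$, and the claim applies with $i=1$ and $j=s$. It gives $e\ge0$, which is absurd. So we need only consider $e\ge0$.

Consider the triples $(e,\xi,g)$ such that $e\ge0$, $g\in\Gamma$, and $[q+e;g+\xi]$ is a monomial of $T$ outside $J$. To each we attach two indices. Let $i$ be the least index with $g_i+\xi_i\in G_i(e)$, and let $l\ge i$ be the largest index with $r_l\ge r_i-1-e$. Call the triple \emph{basic} if $g_j=0$ and $0\le\xi_j\le e$ for all $j>l$.

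If $a_g\ne0$, the claim applies to every $j>l$. It lets us replace these $g_j$ by $0$, one at a time, without changing $a_g$, $i$ or $l$, and the resulting triple is basic. So a nonzero homogeneous $\theta$ has a nonzero coefficient at some basic triple. Therefore $\lambda(\Hom_T(J,T/J))$ is at most the number of basic triples.

We count the basic triples with given $i$ and $l$, using $u=g+\xi$ in place of $\xi$. Since $1\le r_i-1-e\le r_l$, there are at most $r_l$ choices for $e$. There are at most $2^sb_1\cdots b_l$ choices for $g$. For $u_i\in G_i(e)$ there are $b_i(r_i-1-e)\le b_ir_l$ choices, and for every other $u_j$ there are at most $q+e+1\le2q$. The product of these bounds is at most
$$4^sq^{s+1}\,\frac{b_1\cdots b_{l-1}\,b_i}{b_l}.$$
If $i<l$, this is at most $4^sq^{s+1}/B$ by \eqref{growth}. If $i=l<s$, then $u_s=\xi_s$ has at most $e+1\le q/b_l$ possible values, so the bound may be divided by $b_l$. If $i=l=s$, then $u_1\notin G_1(e)$, because $s\ge2$ and $i$ is least. In that case $u_1$ has at most $(b_1+1)(e+1)\le2qb_1/b_s$ possible values, so the bound may be multiplied by $b_1/b_s$. In these two cases \eqref{growth} again gives $4^sq^{s+1}/B$. Summing over $i$ and $l$, we get
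$$\lambda(\Hom_T(J,T/J))\le s^24^sq^{s+1}/B.$$

By \eqref{colength} and Lemma 3, there are $\m$-primary ideals $I_q\subset S$ with
$$\limsup_{q\to\infty}\frac{\lambda(\Hom_S(I_q,S/I_q))}{\lambda(S/I_q)}\le1+\frac{(s+1)s^24^s}{B}.$$
Taking $B$ large and then $q$ large proves the first statement.

Finally, fix $I$ as in the first statement, of colength $n_0$. For any $n$, form a scheme of length $n$ as the disjoint union of $\lfloor n/n_0\rfloor$ translates of $\operatorname{Spec}S/I$ and fewer than $n_0$ reduced points. The tangent space at this point has dimension at most $(1+\epsilon)n+dn_0$, and so does every component through it. Together with Proposition 1, this proves the second statement.
\end{proof}

Since $I$ is $\m$-primary, the punctual Hilbert scheme also has components of dimension less than $(1+\epsilon)n$, where $n=\lambda(S/I)$. Other choices of $T$ give results on products. The first shows that the constant $1$ in Huneke's inequality cannot be increased, even if only large dimensions are considered.

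\begin{thm}
For every $d\ge4$ there are $\m$-primary ideals $J,K\subset S$ with
$$\lambda\big((J\cap K)/JK\big)<\Big(1+\frac{6d^2}{2^d}\Big)\lambda\big(S/(J+K)\big).$$
For every $d\ge9$ there are a hypersurface domain $R=S/(f)$ and $\m R$-primary ideals $\fa,\fb$ with $\lambda(R/\fa\fb)<\lambda(R/\fa)+\lambda(R/\fb)$.
\end{thm}

\begin{proof}
Put $s=d-2$, and let $T$ be the Segre product of $k[v_1,v_2]$ and $k[w_1,\dots,w_s]$. It has dimension $d-1$, and its monomials of degree $h$ are the $v^\alpha w^\beta$ with $|\alpha|=|\beta|=h$. Let $K_q$ be spanned by the monomials with some $\alpha_i\ge q$, and $J_q$ by those with some $\beta_j\ge2q$. These are admissible sequences of ideals. We have $J_q\subseteq K_q$, since $K_q$ contains all forms of degree at least $2q$.

A monomial of $J_q$ of degree at least $3q$ has some $\alpha_i\ge q$ and some $\beta_j\ge2q$, and $w^\beta/w_j^{2q}$ has a factor $w^\gamma$ of degree $q$. Dividing the monomial by $v_i^qw^\gamma\in K_q$ leaves a monomial of $J_q$. So $J_q/J_qK_q$ lives in degrees $2q\le h<3q$, and
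$$\lambda(J_q/J_qK_q)\le3qs\binom{q+s-1}{s}\sim\frac{3s}{s!}\,q^{s+1}.$$
On the other hand,
$$\lambda(T/K_q)=\sum_{0\le\alpha_1,\alpha_2<q}\binom{\alpha_1+\alpha_2+s-1}{s-1}\sim\frac{2^{s+1}-2}{(s+1)!}\,q^{s+1}.$$
Hence
$$\limsup_{q\to\infty}\rho_T(T/J_q,T/K_q)\le\frac{3(d-1)(d-2)}{2^{d-1}-2}<\frac{6d^2}{2^d}.$$
Lemma 3(b) gives the first statement. For $d\ge9$ we have $6d^2<2^d$, so it also gives $\rho_R(R/\fa_q,R/\fb_q)<1$ for large $q$. By the identity in its proof, this is the second statement.
\end{proof}

For general modules, the failure of Lichtenbaum's positivity over a hypersurface goes back to Dutta, Hochster and McLaughlin \cite{DHM}. We next show that the ratio need not grow with $d$ even when the two ideals are equal and define a Gorenstein ring.

\begin{thm}
For every $d$ there is an $\m$-primary ideal $I\subset S$ such that $S/I$ is Gorenstein and $\lambda(I/I^2)<42\,\lambda(S/I)$. For all large $n$, the Gorenstein locus of $\Hilb^n(\A^d)$ has a component of dimension less than $42n$.
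\end{thm}

\begin{proof}
We begin with a volume estimate. Write $t_1\ge\dots\ge t_r\ge0$ for the eigenvalues of a positive semidefinite real symmetric $r\times r$ matrix, and set $t_2=0$ if $r=1$. In the cone of these matrices, we claim that
\begin{equation}\label{volume}
\kappa_r:=\frac{\vol\{t_1>1,\ t_1+t_2\le2\}}{\vol\{t_1\le1\}}<13.4.
\end{equation}
Clearly $\kappa_1=1$. Let $r\ge2$ and $D=\binom{r+1}{2}$. By Weyl's integration formula, we may compute volumes with the density $\prod_{i<j}(t_i-t_j)$ on the eigenvalues. Let $H(y,x)$ be the integral of this density, with $t_1=x$, over $y\ge t_2\ge\dots\ge t_r\ge0$. It is a homogeneous polynomial of degree $D-1$. The denominator of $\kappa_r$ becomes $\int_0^1H(x,x)\,dx=H(1,1)/D$, and the numerator becomes $\int_0^1H(1-z,1+z)\,dz$.

We use the following case of Aomoto's formula \cite{A}. For the probability measure on $[0,1]^m$ proportional to $\prod_{i<j}|z_i-z_j|$, the mean of $z_1\cdots z_j$ is $\prod_{i=1}^j(m+2-i)/(2m+3-i)$. Apply this with $m=r-1$ to the variables $1-t_2,\dots,1-t_r$, after expanding $\prod_{i\ge2}(y+1-t_i)$ in powers of $y$. This gives
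$$\frac{H(1,1+y)}{H(1,1)}=\sum_{j=0}^{r-1}\frac{y^j}{j!\,(j+1)!}\prod_{i=1}^j(r-i)(r+1+i).$$
Now $H(1-z,1+z)=(1-z)^{D-1}H(1,1+2z/(1-z))$. Integrating term by term, we obtain
$$\kappa_r=\sum_{j=0}^{r-1}\frac{2^j}{(j+1)!}\prod_{i=1}^j\frac{(r-i)(r+1+i)}{D-i}.$$
Since $(r-i)(r+1+i)=2D-i(i+1)\le2(D-i)$, we conclude that $\kappa_r\le\sum_{j\ge0}4^j/(j+1)!=(\exp(4)-1)/4$. This proves \eqref{volume}.

We may assume that $d\ge2$. By Gauss's theorem, $d-1$ is a sum of at most three numbers $\binom{r+1}{2}$ with $r\ge1$. Let $V$ be the space of real symmetric block diagonal matrices with these block sizes $r$, so that $\dim V=d-1$. Let $L\subset V$ be the lattice of integer matrices, and normalize volume so that $L$ has covolume one. Let $\sigma\subset V$ be the positive semidefinite cone, let $\one$ be the identity matrix, and put $\tau=\tr\one$.

Put $\Omega_1=\sigma\cap(\one-\sigma)$. Let $\Omega_2$ consist of the $X\in\sigma$ such that every block has $t_1+t_2\le2$ and at most one block has $t_1>1$. By \eqref{volume},
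$$\vol\Omega_2<(1+3\cdot13.4)\vol\Omega_1=41.2\vol\Omega_1.$$

Every positive definite $X\in V$ outside $\Omega_2$ is a sum of two positive definite matrices in $V$, each with an eigenvalue greater than $1$. It suffices to find semidefinite summands, since these can then be moved slightly toward $X/2$. This is immediate if two blocks have $t_1>1$, or if a block of size one has $t_1>2$. Otherwise some larger block has $t_1+t_2>2$. Let $v_1,v_2$ be corresponding orthonormal eigenvectors, and put $p_\pm=(\sqrt{t_1}\,v_1\pm\sqrt{t_2}\,v_2)/\sqrt2$. Then $|p_\pm|>1$ and $X-p_+p_+^{\mathsf T}-p_-p_-^{\mathsf T}\in\sigma$, so $p_+p_+^{\mathsf T}$ and $X-p_+p_+^{\mathsf T}$ are suitable summands.

For $\eta>0$ put $\sigma_\eta=\{X\in V:X+\eta(\tr X)\one\in\sigma\}$. This is a closed convex cone with $\sigma\setminus\{0\}$ in its interior, and the trace is positive on $\sigma_\eta\setminus\{0\}$. Let $U_\eta\subset V$ be the open set of positive definite matrices with an eigenvalue greater than $1+\eta\tau$, and put
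$$F_\eta=\{X\in\sigma_\eta:\tr X\le3\tau\}\setminus(U_\eta+U_\eta).$$
These compact sets decrease as $\eta\to0$. By the previous paragraph, their intersection lies in the union of $\Omega_2$ and the boundary of $\sigma$. So we can fix $\eta$ with $\vol F_\eta<41.2\vol\Omega_1$.

Choose a rational polyhedral cone $\sigma'$ with $\sigma\subseteq\sigma'\subseteq\sigma_\eta$, and let $T=k[\sigma'\cap L]$, graded by the trace. Let $\varphi_q:T\to k$ take the coefficient of the monomial $q\one$, and put $J_q=\{y\in T:\varphi_q(yT)=0\}$. This ideal is spanned by the monomials $X$ with $q\one-X\notin\sigma'$. It contains all monomials of trace greater than $q\tau$ and all lattice points of $qU_\eta$, and it contains no lattice point of $q\Omega_1$. Hence $J_q$ is admissible, and
$$\liminf_{q\to\infty}q^{1-d}\lambda(T/J_q)\ge\vol\Omega_1.$$

The semigroup $\sigma'\cap L$ is finitely generated. So for large $q$ each monomial of trace greater than $3q\tau$ splits into two factors of trace greater than $q\tau$, and lies in $J_q^2$. Next let $C\subset U_\eta+U_\eta$ be compact. There is $\delta>0$ such that each point of $C$ is a sum of two points whose $\delta$-neighborhoods lie in $U_\eta$. For large $q$, rounding one summand shows that each lattice point of $qC$ is a sum of two lattice points of $qU_\eta$, and so lies in $J_q^2$. Thus, given any neighborhood $W$ of $F_\eta$, all monomials outside $J_q^2$ lie in $qW$ for large $q$. Therefore
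$$\limsup_{q\to\infty}q^{1-d}\lambda(T/J_q^2)\le\vol F_\eta,$$
and $\limsup\rho_T(T/J_q,T/J_q)<40.2$.

Let $R\subseteq T$ be the hypersurface ring constructed before Lemma 3, and put $\fa_q=\{y\in R:\varphi_q(yR)=0\}$. Then $J_q\cap R\subseteq\fa_q$, and $c\,\fa_q\subseteq J_q$ because $cT\subseteq R$. So $\fa_q$ is a shadow of $J_q$. The form $(y,z)\mapsto\varphi_q(yz)$ is nondegenerate on $R/\fa_q$, so this ring is Gorenstein. By Lemma 3, for large $q$ the preimage $I$ of $\fa_q$ is $\m$-primary and satisfies $\lambda(I/I^2)<41.2\,\lambda(S/I)$.

Since $S/I$ is Gorenstein, $\Hom_S(I,S/I)$ has the same length as $I/I^2$. The last statement follows by taking disjoint unions, as in Theorem 2.
\end{proof}

Theorem 2 does not extend to $d=2$, where $\Hilb^n(\A^2)$ is irreducible of dimension $2n$ \cite{F}. Our construction says nothing for $d=3$; whether $\Hilb^n(\A^3)$ has a component of dimension less than $3n$ is one of the problems in \cite{J2}. The constant $42$ is surely not optimal, and we have not been able to make squares behave like the products in Theorem 4.

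\medskip

Question: \emph{Let $Q$ be an unramified regular local ring of dimension at least three, and let $I$ be primary to its maximal ideal. Is $\lambda(I/I^2)>2\,\lambda(Q/I)$?}

\medskip

Every complete ramified regular local ring is a hypersurface in an unramified one. So by the argument of Lemma 3(b), a positive answer would extend Huneke's theorem to squares in the ramified case. Theorem 4 shows that the corresponding inequality for two different ideals is false.

\begin{thebibliography}{DHM}

\bibitem[A]{A} K. Aomoto, \emph{Jacobi polynomials associated with Selberg integrals}, SIAM J. Math. Anal. \textbf{18} (1987), 545--549.

\bibitem[BI]{BI} J. Brian\c{c}on and A. Iarrobino, \emph{Dimension of the punctual Hilbert scheme}, J. Algebra \textbf{55} (1978), 536--544.

\bibitem[DHM]{DHM} S. P. Dutta, M. Hochster and J. E. McLaughlin, \emph{Modules of finite projective dimension with negative intersection multiplicities}, Invent. Math. \textbf{79} (1985), 253--291.

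\bibitem[F]{F} J. Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem[Ha]{Ha} M. Haiman, \emph{$t,q$-Catalan numbers and the Hilbert scheme}, Discrete Math. \textbf{193} (1998), 201--224.

\bibitem[Hu]{Hu} C. Huneke, \emph{Ideals defining Gorenstein rings are (almost) never products}, Proc. Amer. Math. Soc. \textbf{135} (2007), 2003--2005; arXiv:1408.7095.

\bibitem[HS]{HS} C. Huneke and I. Swanson, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Ser. \textbf{336}, Cambridge University Press, 2006.

\bibitem[I]{I} A. Iarrobino, \emph{Hilbert scheme of points: overview of last ten years}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2, Amer. Math. Soc., 1987, 297--320.

\bibitem[IE]{IE} A. Iarrobino and J. Emsalem, \emph{Some zero-dimensional generic singularities; finite algebras having small tangent space}, Compositio Math. \textbf{36} (1978), 145--188.

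\bibitem[J1]{J1} J. Jelisiejew, \emph{Elementary components of Hilbert schemes of points}, J. Lond. Math. Soc. (2) \textbf{100} (2019), 249--272.

\bibitem[J2]{J2} J. Jelisiejew, \emph{Open problems in deformations of Artinian algebras, Hilbert schemes and around}, Contemp. Math. \textbf{805}, Amer. Math. Soc., 2024, 3--25.

\bibitem[L]{L} S. Lichtenbaum, \emph{On the vanishing of Tor in regular local rings}, Illinois J. Math. \textbf{10} (1966), 220--226.

\bibitem[M]{M} P. Monsky, \emph{The Hilbert--Kunz function}, Math. Ann. \textbf{263} (1983), 43--49.

\bibitem[SS]{SS} M. Satriano and A. P. Staal, \emph{Small elementary components of Hilbert schemes of points}, Forum Math. Sigma \textbf{11} (2023), e45.

\end{thebibliography}

\end{document}
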